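\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{notat}{Notation}
\newcommand\z{\mathbb{Z}}
\newcommand\oo{\mathcal{O}}
\newcommand\mm{\mathfrak{m}}
\newcommand\tu{\mathcal{T}}
\newcommand\spe{\operatorname{Spec}}

\begin{document}
\title{Dual complexes in mixed characteristic;\\
simple homotopy invariance without weak factorization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the homotopy type of the dual complex of a strict normal
crossings divisor $D$ on a regular finite-dimensional Noetherian scheme
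does not change under proper modifications along $D$. There are no
restrictions on the characteristic, on the residue fields, or on
ramification. This extends the theorem of Danilov, Stepanov, and
Thuillier to mixed characteristic.

For schemes of finite type over a field, over $\z$, or over any excellent
base of dimension at most $2$, we show that even the {\it simple} homotopy
type is preserved. No form of weak factorization is used.

As consequences, the Berkovich space of a smooth projective variety over a
complete discretely valued field deformation retracts onto the skeleton
of any regular model with strict normal crossings, and the dual complex of
a resolution of an isolated quotient singularity is contractible in any
characteristic. The proofs combine the vanishing of negative $K$-groups
with tilting.
\end{abstract}

\tableofcontents

\section*{Introduction}

The purpose of this paper is to prove the invariance of dual complexes for
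arbitrary regular schemes. The {\it dual complex} $\Delta(D)$ of a strict
normal crossings (snc) divisor $D$ on a regular scheme $X$ has a vertex
for each component of $D$, and a simplex for each connected component of
an intersection of components. Usually $X$ is a resolution of a
singularity, a compactification, or a model of a variety over a discretely
valued field. One would like $\Delta(D)$ to be independent of this choice.

Call two such pairs $(X_1,D_1)$ and $(X_2,D_2)$ {\it equivalent} if there
are proper morphisms $g_a:Y\to X_a$ ($a=1,2$) such that $g_a$ is an
isomorphism over $X_a\setminus D_a$ and $g_1^{-1}(D_1)=g_2^{-1}(D_2)$ as
sets. This covers two snc compactifications of a scheme, two snc models of
a variety, and two resolutions that modify a scheme only along a given
closed subset and turn this subset into an snc divisor. Our results are as
follows.

\begin{enumerate}
\item Equivalent pairs have homotopy equivalent dual complexes
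(Theorem \ref{tmain}).

\item If the schemes are of finite type over an excellent scheme of
dimension at most $2$, the equivalence is simple (Theorem \ref{tsimple}).

\item The skeleton of any snc model of a smooth projective variety over a
complete discretely valued field is a deformation retract of its Berkovich
space (Corollary \ref{cskel}).

\item Resolutions of isolated quotient singularities, including wild ones
in mixed characteristic, have contractible dual complexes
(Corollary \ref{cquot}).
\end{enumerate}

Let us explain where the difficulty lies. Equivalent pairs have the same
{\it link} $L$, which is a compact space of valuations, and there is a
retraction $\rho:L\to\Delta(D)$. Over a perfect field one contracts the
fibres of $\rho$ by perturbing local coordinates. A ring such as
$\z_p[[x_1,\dots,x_d]]/(p-\varphi(x))$ does not admit these perturbations,
since they would have to move the number $p$.

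We therefore treat cohomology and coverings separately. The fibres of
$\rho$ are acyclic because regular rings and valuation rings have no
negative $K$-theory. This says nothing about perfect fundamental groups.
Purity of the branch locus would not help either: Higman's group is the
fundamental group of a finite acyclic complex and has no non-trivial
finite quotients. To deal with infinite coverings we adjoin $p$-power
roots of the coordinates and tilt. After tilting the coordinates can be
perturbed, and simple connectedness descends because the tower is totally
ramified at one point. Lastly, the Whitehead torsion is computed from two
filtrations of $L$; the finiteness needed for this comes from alterations.

We turn to earlier work. For varieties in characteristic $0$ the
invariance of the homotopy type is due to Danilov \cite{dan} and Stepanov
\cite{ste}. Weak factorization gives the simple homotopy type as well; see
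\cite{kos}, \cite{pay}, and \cite{abw}. By \cite{at} this method is
available for quasi-excellent $\mathbb{Q}$-schemes. Thuillier \cite{thu}
proved the invariance of the homotopy type for varieties over perfect
fields, and the plan of comparing dual complexes through a space of
valuations is his. Berkovich \cite{ber} constructed deformation
retractions onto skeleta of pluri-stable (in particular, semistable)
models over any non-archimedean field. Non-reduced special fibres were
treated in residue characteristic $0$ by Nicaise and Xu \cite{nx}, and the
retraction map for an arbitrary snc model is defined in \cite{mn}. Dual
complexes of quotient singularities were studied by Kerz and Saito
\cite{kes} for varieties over perfect fields, and by Lorenzini \cite{lor}
in dimension $2$. To the best of our knowledge, statement 1 was open in
mixed characteristic, statement 2 was open already for varieties in
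characteristic $p$, and statement 3 was open for general snc models in
mixed characteristic. We say nothing about the existence of resolutions.

The tools are also borrowed. Kerz, Strunk, and Tamme \cite{kst} identified
the lowest possible negative $K$-group with top cdh-cohomology, and
Dahlhausen \cite{dah} carried this over to Riemann--Zariski and rigid
spaces. For complex varieties the relations between negative $K$-groups,
weights, and dual complexes were recently studied in \cite{bps} and
\cite{bur}. Tilting goes back to Fontaine and was developed in \cite{sch}
and \cite{ked}, among other places. The tower of \S\ref{stilt} is the
standard one that is used for purity theorems; see \cite{ces}.

The paper is organized as follows. In \S\ref{sprel} we recall links and
dual complexes, and collect some topological lemmas. In \S\ref{sacyc} we
prove that the fibres of $\rho$ are acyclic. In \S\ref{ssc} we prove that
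they are simply connected, and deduce homotopy invariance. \S\ref{sappl}
contains the computation of the torsion and the two corollaries.

\begin{notat}
Unless stated otherwise, schemes are separated, Noetherian, and of finite
Krull dimension. A {\it pair} $(X,Z)$ is a scheme together with a closed
subset. It is an {\it snc pair} if $X$ is regular and $Z$ is the support
of a strict normal crossings divisor.

A {\it semivaluation} on a ring $B$ is a map $v:B\to[0,\infty]$ such that
$v(0)=\infty$, $v(1)=0$, $v(ab)=v(a)+v(b)$, and
$v(a+b)\ge\min(v(a),v(b))$.

Cohomology of a topological space is sheaf cohomology. A compact Hausdorff
space $F$ is {\it acyclic} if $R\Gamma(F,\z)=\z$; then $R\Gamma(F,A)=A$
for any abelian group $A$. A {\it torsor} is a torsor under a discrete
(possibly infinite) group. A space is {\it $1$-connected} if it is
connected and all torsors on it are trivial. A {\it local system} is a
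sheaf associated with a $G$-torsor and a $G$-module.

$KH$ denotes Weibel's homotopy $K$-theory.
\end{notat}

\section{Preliminaries: links and dual complexes}\label{sprel}

In \S\ref{slinks} we define the link of a pair and compare it with a
Riemann--Zariski space. \S\ref{stop} contains the general topology that we
need. In \S\ref{sdual} we describe the retraction of a link onto a dual
complex, together with its fibres.

\subsection{Links of pairs}\label{slinks}

The following space is a normalized version of Thuillier's generic fibre;
cf. \cite{thu} and \cite{fan}.

\begin{defi}
Let $(X,Z)$ be a pair, and let $I$ be the ideal of $Z_{red}$. Consider a
point $u\in X\setminus Z$ and a real valuation $v$ of $\kappa(u)$ that has
a centre on $X$. For a coherent ideal $J\subset\oo_X$ let
$v(J)\in[0,\infty]$ be the minimum of $v$ on the stalk of $J$ at the
centre.

The {\it link} $L(X,Z)$ is the set of those $(u,v)$ for which $v(I)=1$; in
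particular, the centre lies in $Z$. It carries the weakest topology for
which all the functions $v\mapsto v(J)$ are continuous.
\end{defi}

A morphism $g:X'\to X$ gives a continuous map $L(X',g^{-1}Z)\to L(X,Z)$,
by restricting and rescaling valuations. We will often omit the closed
subset from the notation.

Let $T$ be the limit, in locally ringed spaces, of all blow-ups of $X$
with centres supported on $Z$. Let $T_Z\subset T$ be the preimage of $Z$.

\begin{pr}\label{plink}
1. The points of $T$ correspond to the couples $(u,V)$, where
$u\in X\setminus Z$ and $V$ is a valuation ring of $\kappa(u)$ with a
centre on $X$, such that only the generic point of $\spe V$ maps to
$X\setminus Z$. The local ring of $T$ at $(u,V)$ is
$\oo_{X,u}\times_{\kappa(u)}V$.

2. $L=L(X,Z)$ is compact Hausdorff. There is a continuous surjection
$s:T_Z\to L$ such that $R\Gamma(L,M)\cong R\Gamma(T_Z,s^*M)$ for every
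sheaf $M$ of abelian groups. The cohomological dimension of $L$ is at most
$\dim X$.

3. If $g:X'\to X$ is proper and is an isomorphism over $X\setminus Z$,
then $L(X')\to L(X)$ is a homeomorphism. If $g$ is an immersion, this map
is a closed embedding. For $x\in X$ we have
$L(\spe\oo_{X,x})=\bigcap_{U\ni x}L(U)$, where $U$ runs through open
subschemes.
\end{pr}

\begin{proof}
1. This is the usual description of the relative Riemann--Zariski space;
see \cite{tem}, Proposition 2.2.1 and Corollary 3.4.7.

2. For $(u,V)\in T_Z$ the radical of $IV$ is a prime of height one. The
localization of $V$ at this prime defines $s(u,V)$; the map $s$ is clearly
onto. For a rational number $c=m/n>0$ the conditions $J^nV\subset I^mV$
and $J^nV\supset I^mV$ are open on $T_Z$. The preimages of $\{v(J)>c\}$
and of $\{v(J)<c\}$ are unions of such sets. Hence $s$ is continuous and
$L$ is quasi-compact. The functions $v(J)$ determine the centre of $v$ and
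the semivaluation on an affine neighbourhood of it, so $L$ is Hausdorff.

Let $y\in L$. If $K$ is a compact neighbourhood of $y$ inside an open set
$N$, then some quasi-compact open subset of $T_Z$ lies between $s^{-1}K$
and $s^{-1}N$. The cohomology of spectral spaces commutes with cofiltered
limits, so $(Rs_*s^*M)_y=R\Gamma(s^{-1}(y),M_y)$. The fibre $s^{-1}(y)$ is
irreducible, its generic point being the valuation ring of $y$. Thus
$Rs_*s^*M=M$. The bound on the dimension holds since $T_Z$ is a limit of
Noetherian spaces of dimension at most $\dim X$.

3. The first map is bijective by the valuative criterion, and the second
one is injective; all these spaces are compact Hausdorff. Both sides of
the last equality consist of the points whose centre specializes to $x$.
\end{proof}

\subsection{Some general topology}\label{stop}

We will use the following standard facts freely. If $F$ is a closed subset
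of a compact Hausdorff space, then any torsor on $F$ extends to a
neighbourhood of $F$, and so does any section over $F$ of a sheaf on the
ambient space. The cohomology of a decreasing intersection of compact
Hausdorff spaces is the colimit of their cohomology.

\begin{defi}
A map of compact Hausdorff spaces is a {\it \v Cech equivalence} if it
induces an equivalence of the categories of $G$-torsors for every $G$, and
an isomorphism on cohomology with coefficients in every local system.
\end{defi}

\v Cech equivalences have the two-out-of-three property. By the Whitehead
theorem, a \v Cech equivalence of finite CW-complexes is a homotopy
equivalence.

\begin{lem}\label{ltop}
I Let $\rho:L\to P$ be a map of compact Hausdorff spaces with acyclic
fibres.

1. $M\cong R\rho_*\rho^*M$ for any sheaf $M$ of abelian groups on $P$.

2. The functor $\rho^*$ is fully faithful on $G$-torsors. Its essential
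image consists of the torsors that are trivial on every fibre.

3. If the fibres are also $1$-connected, then $\rho$ is a \v Cech
equivalence. Homotopy equivalences of compact Hausdorff spaces are
\v Cech equivalences.

II Let $\pi:Y\to B$ be an open proper surjection of locally compact
Hausdorff spaces. Suppose that $Y$ is $1$-connected and that some fibre of
$\pi$ is a single point. Then $B$ is $1$-connected.

III (Floyd.) Let a finite group $G$ act on a compact Hausdorff space $F$
of finite cohomological dimension. If $H^*(F,\z)$ is finitely generated,
then so is $H^*(F/G,\z)$. If $F$ is acyclic, then so is $F/G$.
\end{lem}

\begin{proof}
I Assertion 1 is proper base change. Since the fibres are connected, the
direct image of the constant sheaf $G$ is $G$. A torsor that is trivial on
a fibre is trivial on the preimage of a neighbourhood of the corresponding
point. So if this holds for all fibres, the direct image is a torsor whose
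pullback is the given one. This proves assertion 2 and the first half of
assertion 3. For the second half apply the first one to the projections
$P\times[0,1]\to P$.

II The space $B$ is connected. Let $\mathcal{P}$ be a torsor on $B$, and
choose a section $t$ of $\pi^*\mathcal{P}$. For each $b\in B$ it gives a
function $\pi^{-1}(b)\to\mathcal{P}_b$. Let $B_0$ be the set of those $b$
for which this function is constant. After trivializing $\mathcal{P}$ near
$b$, we may regard $t$ as a locally constant function. If $t$ takes one
value on $\pi^{-1}(b)$, it takes only this value on nearby fibres, since
$\pi$ is closed. If it takes two different values, it takes both of them
on nearby fibres, since $\pi$ is open. So $B_0$ is open and closed, and it
is non-empty by assumption. Hence $B_0=B$, and $t$ descends to a section
of $\mathcal{P}$.

III These are classical consequences of Smith theory; see \cite{flo}, \S5.
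\end{proof}

\subsection{Dual complexes; the retraction $\rho$}\label{sdual}

Let $(X,D)$ be an snc pair, and let $D_j$ be the irreducible components of
$D$. A {\it stratum} is a connected component $S$ of
$\bigcap_{j\in J}D_j$, where $J\neq\emptyset$. It is regular, hence
irreducible. We attach to it the simplex
$\sigma_S=\{w\in\mathbb{R}_{\ge0}^J:\sum w_j=1\}$. The complex $\Delta(D)$
is obtained by identifying $\sigma_{S'}$ with a face of $\sigma_S$
whenever $S\subset S'$.

We call the pair {\it elementary} if $X$ is connected, $D\ne\emptyset$,
and all intersections of components of $D$ are non-empty and connected.
Then $\Delta(D)$ is a simplex. For a stratum $S$, let $X_S$ be the
connected component of $X$ containing $S$, with all the strata that do not
contain $S$ removed. The pair $(X_S,D\cap X_S)$ is elementary.

For $v\in L(X,D)$ let $S$ be the smallest stratum containing the centre of
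$v$. We put $\rho(v)=(v(\oo(-D_j)))_{j\in J}\in\sigma_S$. Then for every
stratum $S$ we have
\begin{equation}\label{esimp}
\rho^{-1}(\sigma_S)=L(X_S).
\end{equation}
The map $\rho:L(X,D)\to\Delta(D)$ is continuous, since it is so on each of
these finitely many closed sets.

\begin{pr}\label{pret}
1. The map $\rho$ has a continuous section $i$.

2. Any fibre of $\rho$ is the intersection of a decreasing sequence of
closed subsets of $L(X,D)$, each of which is the link of an elementary
pair of dimension at most $\dim X$.
\end{pr}

\begin{proof}
1. We recall the construction of monomial valuations; cf. \cite{mn},
\S2.4. Let $R$ be the local ring at the generic point of $S$. Local
equations $x_j$ of the $D_j$, $j\in J$, form a regular system of
parameters of $R$. For $w\in\sigma_S$ filter $R$ by the ideals
$(x^m:\langle m,w\rangle\ge c)$. The associated graded ring is a
polynomial ring over the domain $R/(x_j:w_j>0)$. Hence the filtration
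defines a valuation $i(w)$, and the construction is compatible with
passing to faces. The value of $i(w)$ on $a\ne0$ is the minimum of
$\langle m,w\rangle$ over the finitely many generators $x^m$ of the
smallest monomial ideal containing $a$. So $i$ is continuous, and clearly
$\rho\circ i=\mathrm{id}$.

2. By (\ref{esimp}) we may assume that the pair is elementary, with
components $D_1,\dots,D_r$. Blowing up a stratum $\bigcap_{j\in J}D_j$
gives an snc pair with the same link, in which intersections of components
are again connected or empty. If $\rho(v)=w$, then before rescaling the
value of $v$ on the exceptional divisor is $e=\min_{j\in J}w_j$, and its
value on the strict transform of $D_j$ is $w_j-e$ for $j\in J$. So these
blow-ups do not change the fibres of $\rho$.

Fix $w$, and let $a\in\z^r$. After finitely many blow-ups of strata, no
two intersecting components of the pullback of $\sum a_jD_j$ have
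coefficients of opposite signs. This is the principalization of monomial
ideals, which is a purely combinatorial procedure; see \cite{gow}. Let
$X'$ be the resulting scheme, and choose a stratum $S'$ with
$\rho^{-1}(w)\subset L(X'_{S'})$. The function $\langle a,\rho(v)\rangle$
is either non-negative on the whole of $L(X'_{S'})$, or non-positive on
it.

Now enumerate $\z^r$, and repeat this step for the next vector, starting
from $X'_{S'}$. We obtain a decreasing sequence of links containing
$\rho^{-1}(w)$. For any $w'\neq w$ in the simplex there is an $a$ with
$\langle a,w\rangle>0>\langle a,w'\rangle$. Hence the intersection of the
sequence is $\rho^{-1}(w)$.
\end{proof}

\section{Acyclicity via negative $K$-theory}\label{sacyc}

In \S\ref{scdh} we show that the vanishing of negative $KH$-groups forces
the vanishing of integral cdh-cohomology. In \S\ref{selem} we apply this
to the local rings of $T$ and of $T_D$.

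\subsection{cdh-cohomology with constant coefficients}\label{scdh}

We fix a scheme $X$ and work on the cdh-site of $X$-schemes of finite
type. The following results are known.

\begin{pr}\label{pkh}
1. The cdh-cohomological dimension of $Y$ is at most $\dim Y$.

2. $KH$ is the cdh-sheafification of connective $K$-theory.

3. $KH$ commutes with filtered colimits of rings. It has Mayer--Vietoris
sequences for Milnor squares.

4. The negative $KH$-groups of regular Noetherian schemes and of arbitrary
valuation rings vanish.
\end{pr}

\begin{proof}
For assertion 1 see the appendix of \cite{sv}. Assertion 2 is Theorem 6.3
of \cite{kst}; see also \cite{km}. Assertion 3 and the regular case of
assertion 4 are in \cite{wei}. Valuation rings are treated in \S3 of
\cite{km}.
\end{proof}

\begin{lem}\label{lvan}
Let $(Y_\alpha)$ be a cofiltered system of $X$-schemes of finite type and
of bounded dimension. Suppose that $\varinjlim KH_{-m}(Y_\alpha)=0$ for
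all $m>0$. Then $\varinjlim H^m_{cdh}(Y_\alpha,\z)=0$ for all $m>0$.
\end{lem}

\begin{proof}
Write $H^a(A)=\varinjlim H^a_{cdh}(Y_\alpha,A)$. Suppose that the
assertion fails, and let $m>0$ be the largest integer with
$H^m(\z)\neq0$; it exists by Proposition \ref{pkh}(1). Then $H^a(A)=0$ for
all $a>m$ and all finite abelian groups $A$.

Let $\mathbb{S}_{cdh}$ be the constant sheaf on the sphere spectrum. The
colimit of the descent spectral sequences has the terms
$H^a(\pi_b\mathbb{S})$, and it converges to
$\varinjlim\pi_{b-a}\mathbb{S}_{cdh}(Y_\alpha)$ since $a$ is bounded. The
differentials leaving $H^m(\pi_0\mathbb{S})$ take values in subquotients
of $H^{m+r}(\pi_{r-1}\mathbb{S})$ for $r\ge2$. These groups vanish,
because the higher stable stems are finite. So the edge map
$$\varinjlim\pi_{-m}\mathbb{S}_{cdh}(Y_\alpha)\longrightarrow H^m(\z)$$
is surjective.

On the other hand, sheafifying the unit and the rank map of connective
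$K$-theory gives a factorization $\mathbb{S}_{cdh}\to KH\to\z_{cdh}$, by
Proposition \ref{pkh}(2). Hence the edge map factors through
$\varinjlim KH_{-m}(Y_\alpha)=0$. This is a contradiction.
\end{proof}

\subsection{The cohomology of links}\label{selem}

\begin{pr}\label{pacyc}
1. The link of an elementary pair is acyclic.

2. For any snc pair the fibres of $\rho$ are acyclic.
\end{pr}

\begin{proof}
1. Let $(X,D)$ be elementary, and write $H(Y)=R\Gamma_{cdh}(Y,\z)$. By
Lemma \ref{lvan}, $H(Y)=\z$ for every regular connected $Y$. This applies
to $X$ and to all intersections of components of $D$. Descent for the
closed covering of $D$ by its components gives $H(D)=\z$.

Let $X'$ run through the blow-ups of $X$ with centres supported on $D$,
and let $D'\subset X'$ be the reduced preimage of $D$. We claim that
\begin{equation}\label{erz}
\varinjlim H(X')=R\Gamma(T,\z),\qquad
\varinjlim H(D')=R\Gamma(T_D,\z).
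\end{equation}
Indeed, $H(X')$ is the Zariski hypercohomology of $R\varepsilon_*\z$,
where $\varepsilon$ is the change of topology. Pull these bounded
complexes back to $T$ and take the colimit. We obtain a complex on $T$
whose hypercohomology is $\varinjlim H(X')$. Its stalk at $t$ is
$\varinjlim H(Y_\alpha)$, where $Y_\alpha$ runs through the affine
neighbourhoods of the images of $t$ in the various $X'$. The colimit of
the rings $\oo(Y_\alpha)$ is the local ring $\oo_{T,t}$. By Lemma
\ref{lvan}, the stalk is $\z$ provided that $\oo_{T,t}$ has no negative
$KH$-groups. The same reasoning applies to $T_D$ and its reduced local
rings.

By Proposition \ref{plink}(1), $\oo_{T,t}=\oo_{X,u}\times_{\kappa(u)}V$.
This is a Milnor square. Its other three rings have no negative
$KH$-groups, and $KH_0(V)\to KH_0(\kappa(u))=\z$ is onto. So the negative
$KH$-groups of $\oo_{T,t}$ vanish. The reduced local ring of $T_D$ at $t$
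is $V/\sqrt{IV}$, which is a valuation ring. This proves (\ref{erz}).

The space $T$ is irreducible, so $R\Gamma(T,\z)=\z$. Thus
$H(X)\to\varinjlim H(X')$ is an isomorphism. By cdh-descent the maps
$H(X)\to H(X')$ and $H(D)\to H(D')$ have the same cone. Hence
$H(D)\to\varinjlim H(D')$ is an isomorphism as well. Together with
Proposition \ref{plink}(2), this gives
$$R\Gamma(L(X,D),\z)=R\Gamma(T_D,\z)=H(D)=\z.$$

2. This follows from assertion 1 and Proposition \ref{pret}(2).
\end{proof}

\section{Simple connectedness via tilting; the main theorem}\label{ssc}

In \S\ref{stube} we introduce the tube of a closed point and treat the
case of equal characteristic. In \S\ref{stilt} we pass to mixed
characteristic. In \S\ref{smain} we globalize by induction on the
dimension.

\subsection{Tubes}\label{stube}

Fix $1\le r\le d$. For a ring $B$ with given elements $x_1,\dots,x_d$, let
$\tu(B)$ be the space of semivaluations $v$ on $B$ such that
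$$v(x_1),\dots,v(x_d)>0,\qquad v(x_1\cdots x_r)=1,$$
with the topology of pointwise convergence. We do not assume that $B$ is
Noetherian. The subsets $\tu_\epsilon(B)=\{v:v(x_j)\ge\epsilon\
\text{for all }j\}$ are compact, and their interiors cover $\tu(B)$.
Consequently, a continuous map between two such spaces that preserves the
numbers $v(x_j)$ is proper. If it is bijective, it is a homeomorphism.

Let $(R,\mm)$ be a regular local ring with a regular system of parameters
$x_1,\dots,x_d$, and let $D=V(x_1\cdots x_r)$. Then $\tu(R)$ is the subset
of $L(\spe R,D)$ formed by the points centred at $\mm$; we call it the
{\it tube}. Its elements are $\mm$-adically continuous, so
$\tu(\widehat R)=\tu(R)$. For the same reason $\tu(k[[X]])=\tu(k[X])$ for
a field $k$, where $X=(X_1,\dots,X_d)$.

\begin{lem}\label{ltube}
1. For any field $k$ the space $\tu(k[X])$ is contractible.

2. Let $B'$ be a $B$-algebra that is free of finite positive rank. Then
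$\tu(B')\to\tu(B)$ is surjective and open.
\end{lem}

\begin{proof}
1. We use Berkovich's homotopy \cite{ber}. For $g=\sum c_mX^m$ write
$$g(X_1(1+t_1),\dots,X_d(1+t_d))=\sum_\alpha g_\alpha(X)t^\alpha .$$
For $s\in[0,\infty]$ put $v_s(g)=\min_\alpha(v(g_\alpha)+s|\alpha|)$,
where $\infty\cdot0=0$. By the Gauss lemma $v_s$ is a semivaluation. It
depends continuously on $(v,s)$, and we have $v_s(X_j)=v(X_j)$ and
$v_\infty=v$.

The polynomials $(1+t)^m$ are linearly independent. So the $g_\alpha$ span
the same $k$-vector space as the monomials that occur in $g$, and
$v_0(g)=\min_{c_m\neq0}v(X^m)$. Hence the map $v\mapsto v_0$ factors
continuously through the contractible space
$\{w\in(0,\infty]^d:w_1+\dots+w_r=1\}$.

2. Let $v\in\tu(B)$, and let $\kappa$ be the residue field at the prime
ideal $v^{-1}(\infty)$. The fibre over $v$ consists of the extensions of
$v$ to the residue fields of $B'\otimes_B\kappa$. It is finite and
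non-empty. If $t^N+c_1t^{N-1}+\dots+c_N$ is the characteristic polynomial
of $g\in B'$, then
\begin{equation}\label{enewt}
\min_{v'\mapsto v}v'(g)=\min_j v(c_j)/j,
\end{equation}
and this is a continuous function of $v$.

Let $U'$ be an open neighbourhood of a point $v'$ over $v$. By weak
approximation, after clearing denominators, there exist $g\in B'$ and a
real number $c$ such that $v'(g)<c<v''(g)$ for all the other points $v''$
of the fibre. The open set $U'\cup\{u':u'(g)>c\}$ contains the fibre over
$v$. By properness it contains the fibre over any $u$ near $v$. By
(\ref{enewt}), for $u$ near $v$ this fibre also has a point with
$u'(g)<c$. That point lies in $U'$. So the image of $U'$ is a
neighbourhood of $v$.
\end{proof}

\subsection{Tubes in mixed characteristic}\label{stilt}

We only need tilting for fields. The following two facts can be found in
\cite{ked}, \S\S1.3--1.4.

\begin{enumerate}
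\item[(T1)] Let $\Omega$ be a complete algebraically closed field with a
non-trivial real valuation $v$ and with residue characteristic $p$. Then
$\oo_\Omega^\flat=\varprojlim_{\mathrm{Frob}}\oo_\Omega/p$ is the
valuation ring of a complete perfect field. Its valuation is
$a\mapsto v(a^\sharp)$. Here $a^\sharp\in\oo_\Omega$ is determined by the
congruences $a^\sharp\equiv a_n^{p^n}\pmod{p^{n+1}}$, where $a_n$ is any
lift of the image of $a^{1/p^n}$ in $\oo_\Omega/p$. There is a continuous
ring homomorphism $\theta:W(\oo_\Omega^\flat)\to\oo_\Omega$ with
$\theta([a])=a^\sharp$.

\item[(T2)] Let $F$ be a complete perfect field of characteristic $p$ with
a non-trivial real valuation $u$. Let $\xi\in W(\oo_F)$ be congruent to
$p$ modulo $W(\mm_F)$. Then $W(\oo_F)/(\xi)$ is the valuation ring of a
complete real-valued field. Each of its elements is a unit times the class
of some $[a]$, and the valuation of this class is $u(a)$.
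\end{enumerate}

We allow $\Omega$ to have characteristic $p$ in (T1), and $\xi$ to be
divisible by $p$ in (T2). In these cases the statements are trivial.

\begin{pr}\label{ptube}
The tube of any regular local ring is $1$-connected.
\end{pr}

\begin{proof}
We may assume that $R$ is complete; let $k$ be its residue field. If $R$
contains a field, then $R=k[[x_1,\dots,x_d]]$, and Lemma \ref{ltube}(1)
applies. Otherwise let $p$ be the characteristic of $k$, and let $C\to R$
be a Cohen ring. The map $C[[X]]\to R$, $X_j\mapsto x_j$, is onto. So
$p=\varphi(x)$ for some $\varphi\in(X_1,\dots,X_d)$. The element
$p-\varphi$ is a regular parameter of $C[[X]]$, and comparing dimensions
gives $R=C[[X]]/(p-\varphi)$.

{\it Step 1: the tower.} Choose lifts $b_\lambda\in C$ of a $p$-basis of
$k$. For a finite set $\Lambda$ of indices and for $n\ge0$ put
$$C_{\Lambda,n}=C[b_\lambda^{1/p^n}:\lambda\in\Lambda],\qquad
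R_{\Lambda,n}=C_{\Lambda,n}[[X^{1/p^n}]]/(p-\varphi).$$
The ring $C_{\Lambda,n}$ is a discrete valuation ring with uniformizer
$p$. The ring $R_{\Lambda,n}$ is regular local with parameters
$x_j^{1/p^n}$. All the transition maps are finite and free. Denote the
colimits by $C_\infty$ and $R_\infty$. The residue field $k'$ of
$C_\infty$ is the perfect closure of $k$, and the completion of $C_\infty$
is $W(k')$.

We have $\tu(R_\infty)=\varprojlim\tu(R_{\Lambda,n})$. By Lemma
\ref{ltube}(2), the proper map $\tu(R_\infty)\to\tu(R)$ is surjective and
open.

The $\mm$-adic valuation of $R$, suitably rescaled, is a point of
$\tu(R)$. The valuation defined by the maximal ideal of $R_{\Lambda,n}$
extends it, with ramification index $p^n$ and residue degree
$p^{n(d-1+|\Lambda|)}$. The product of these two numbers is the degree of
$R_{\Lambda,n}$ over $R$. So there is no other extension, and the fibre of
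$\tu(R_\infty)$ over this point is a single point.

In view of Lemmas \ref{ltop}(II) and \ref{ltube}(1), it remains to
construct a homeomorphism from $\tu(R_\infty)$ to $\tu(A)=\tu(k'[X])$,
where $A=k'[X^{1/p^\infty}]$.

{\it Step 2: the map $v\mapsto v^\flat$.} A point $v\in\tu(R_\infty)$
comes from a homomorphism $\jmath:R_\infty\to\oo_\Omega$ with $\Omega$ as
in (T1); note that $v(p)\ge\min v(x_j)>0$. Since $A$ is perfect, the
composition
$$A=C_\infty[X^{1/p^\infty}]/p\longrightarrow R_\infty/p
\longrightarrow\oo_\Omega/p$$
lifts uniquely to $\jmath^\flat:A\to\oo_\Omega^\flat$. Let $v^\flat$ be the
resulting semivaluation on $A$. Then $v^\flat(X_j)=v(x_j)$, so
$v^\flat\in\tu(A)$.

For $g\in A$ choose lifts $g_n\in C_\infty[X^{1/p^\infty}]$ of
$g^{1/p^n}$. Then
$\jmath^\flat(g)^\sharp\equiv\jmath(g_n)^{p^n}\pmod{p^{n+1}}$. Hence
\begin{equation}\label{eflat}
e^{-v^\flat(g)}=\lim_n e^{-p^nv(g_n)},
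\end{equation}
uniformly on each $\tu_\epsilon(R_\infty)$. So $v^\flat$ does not depend
on $\Omega$, and $v\mapsto v^\flat$ is continuous. It suffices to prove
that this map is bijective.

{\it Step 3: the inverse map.} Let $u\in\tu(A)$, and let $F$ be its
completed residue field. This field is perfect, and its valuation is
non-trivial since $u(X_1\cdots X_r)=1$. For any non-zero
$\varpi\in\mm_F$ the ring $W(\oo_F)$ is $(p,[\varpi])$-adically complete.
So the inclusion $C_\infty\subset W(k')$ and the rule
$X_j^{1/p^n}\mapsto[X_j^{1/p^n}]$ define compatible homomorphisms
$$\psi:C_{\Lambda,n}[[X^{1/p^n}]]\longrightarrow W(\oo_F).$$
The element $\xi=\psi(p-\varphi)$ satisfies the assumption of (T2). We
obtain a homomorphism $R_\infty\to W(\oo_F)/(\xi)$, and so a point
$u^\sharp\in\tu(R_\infty)$. Since
$\psi(g_n)^{p^n}\equiv[g]\pmod{p^{n+1}}$, formula (\ref{eflat}) gives
$(u^\sharp)^\flat=u$.

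Conversely, suppose that $u=v^\flat$. Then $\jmath^\flat$ extends to an
isometric embedding $\oo_F\to\oo_\Omega^\flat$. Composing with $\theta$,
we obtain $\theta_F:W(\oo_F)\to\oo_\Omega$. We claim that
$\theta_F\circ\psi$ is the map induced by $\jmath$. The two maps agree on
the $X_j^{1/p^n}$ by construction. They agree on $C_\infty$, since a
homomorphism from $W(k')$ to a $p$-complete ring is determined by its
reduction modulo $p$. They agree on power series by continuity.

Thus $\theta_F(\xi)=0$, and $\jmath$ factors through $W(\oo_F)/(\xi)$. The
map $W(\oo_F)/(\xi)\to\oo_\Omega$ preserves the valuations of units and of
the classes $[a]$. By (T2) it preserves all valuations. Therefore
$v=u^\sharp$.
\end{proof}

\subsection{Homotopy invariance of dual complexes}\label{smain}

\begin{theo}\label{tmain}
I Let $(X,D)$ be an snc pair. Then the fibres of
$\rho:L(X,D)\to\Delta(D)$ are acyclic and $1$-connected. In particular,
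$\rho$ and $i$ are \v Cech equivalences.

II Let $(X_1,D_1)$ and $(X_2,D_2)$ be equivalent snc pairs. Identify their
links by Proposition \ref{plink}(3). Then
$$h=\rho_2\circ i_1:\Delta(D_1)\longrightarrow\Delta(D_2)$$
is a homotopy equivalence.
\end{theo}

\begin{proof}
I Acyclicity is Proposition \ref{pacyc}(2). By Lemma \ref{ltop}(I.3) it
remains to prove that the fibres are $1$-connected. We use induction on
$n=\dim X$; for $n=0$ there is nothing to prove.

A torsor on a fibre extends to a neighbourhood of it. By Proposition
\ref{pret}(2), it therefore extends to the link of an elementary pair of
dimension at most $n$. So we may assume that $(X,D)$ is elementary, and we
must show that any $G$-torsor $\mathcal{P}$ on $L(X,D)$ is trivial.

First let $x\in D$ and $R=\oo_{X,x}$. We show that $\mathcal{P}$ is
trivial on $L(\spe R)$. Let $X'$ be the blow-up of $\spe R$ at $x$. Let
$E$ be its exceptional divisor, and let $D'$ be the preimage of $D$. Every
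stratum of $D'$ that is not contained in $E$ meets $E$ in a non-empty
linear subspace. So $\Delta(D')$ is a cone with vertex $E$, and it is
contractible.

Consider the fibre of $\rho':L(\spe R)=L(X')\to\Delta(D')$ over a point
$w$. If the $E$-coordinate of $w$ is positive, this fibre lies in the tube
$\tu(R)$. Then $\mathcal{P}$ is trivial on it by Proposition \ref{ptube}.
If this coordinate is zero, the fibre is a fibre of the retraction for the
punctured spectrum of $R$, which has dimension less than $n$. Then
$\mathcal{P}$ is trivial on it by the inductive assumption. By Lemma
\ref{ltop}(I.2), the restriction of $\mathcal{P}$ to $L(\spe R)$ comes
from $\Delta(D')$. Hence it is trivial. By Proposition \ref{plink}(3),
$\mathcal{P}$ is then trivial on $L(U)$ for some open $U\ni x$.

Now we glue. For an open $W\subset D$ let $L_W$ be the set of points of
the link that are centred in $W$. It equals $L(U)$ for any open $U$ with
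$U\cap D=W$. A finite open covering of $W$ gives a finite closed covering
of $L_W$. So $\mathcal{Q}(W)=\Gamma(L_W,\mathcal{P})$ is a Zariski sheaf
on $D$. The map $L_W\to\Delta(W)$ has connected fibres, so the connected
components of $L_W$ correspond to those of $W$. Together with the local
triviality proved above, this shows that $\mathcal{Q}$ is a $G$-torsor on
$D$.

A torsor on an irreducible space is trivial. Choose a point $z$ that lies
on all the components $D_j$, and an element of $\mathcal{Q}_z$. This
element extends uniquely to a section over each $D_j$. These sections
agree on the intersections $D_j\cap D_l$, since the latter are connected
and contain $z$. So $\mathcal{Q}$ has a global section, and $\mathcal{P}$
is trivial.

II By assertion I, $h$ is a \v Cech equivalence of finite CW-complexes.
\end{proof}

\begin{rema}
Excellence was not used. Completions only occur in the study of tubes,
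which do not change under completion.
\end{rema}

\section{Whitehead torsion; applications}\label{sappl}

In \S\ref{sfin} we prove that links of singular schemes have finitely
generated cohomology. In \S\ref{ssimple} we deduce that the map $h$ is
simple. \S\ref{scor} deals with Berkovich skeleta and with quotient
singularities.

Throughout \S\ref{sfin} and \S\ref{ssimple}, $B$ is an excellent scheme of
dimension at most $2$.

\subsection{Finiteness for links}\label{sfin}

We use the following theorem of de Jong (\cite{dj}, Theorem 5.13 and
Corollary 5.15). Let $X$ be an integral $B$-scheme of finite type, and let
$Z\subsetneq X$ be closed. Then there exist an alteration $g:X'\to X$ and
a finite group $G$ acting on $X'$ over $X$ with the following properties:
$X'$ is regular and integral, $g^{-1}(Z)$ is contained in an snc divisor,
and the extension $K(X')^G/K(X)$ is purely inseparable.

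\begin{pr}\label{pfin}
Let $(X,Z)$ be a pair with $X$ of finite type over $B$. Then
$H^*(L(X,Z),\z)$ is finitely generated.
\end{pr}

\begin{proof}
We use induction on $\dim X$. The links of the irreducible components form
a closed covering of $L(X)$. By Mayer--Vietoris we may assume that $X$ is
integral. If $Z=X$, the link is empty. Otherwise, after blowing up $Z$, we
may assume that $Z$ is the support of a Cartier divisor.

Choose $g$ and $G$ as above. Then $(X',g^{-1}Z)$ is an snc pair. By
Theorem \ref{tmain}(I), $L(X')$ has finitely generated cohomology. Choose
a closed $Y\subsetneq X$ such that $X\setminus Y$ is normal and $g$ is
finite over it; put $Y'=g^{-1}(Y)$. The links $L(Y)$ and $L(Y')$ have
finitely generated cohomology by the inductive assumption. By Proposition
\ref{plink}(2) and Lemma \ref{ltop}(III), the same holds for $L(X')/G$ and
$L(Y')/G$.

The scheme $X'\setminus Y'$ is the normalization of $X\setminus Y$ in a
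normal field extension, and $G$ maps onto the automorphism group of this
extension. So $G$ permutes transitively the points above any
$u\in X\setminus Y$. The residue extensions are normal, and the
decomposition groups map onto their automorphism groups. Hence $G$ also
permutes transitively the extensions of any valuation of $\kappa(u)$.

Thus the map of compact Hausdorff spaces $L(X')/G\to L(X)$ is bijective
over the complement of $L(Y)$. It follows that
$$H^*(L(X),L(Y);\z)\cong H^*(L(X')/G,\,L(Y')/G;\z).$$
The long exact sequences of these two pairs finish the proof.
\end{proof}

\subsection{Simple homotopy invariance}\label{ssimple}

Let $\pi$ be a group, and let $\Lambda=\z[\pi]$. A {\it simple structure}
on a complex of right $\Lambda$-modules is an isomorphism, in the derived
category, with a finite complex of based free modules of finite rank. Two
such isomorphisms are identified if they differ by an equivalence with
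zero torsion in the Whitehead group $Wh(\pi)$. We recall two standard
facts; see \cite{mil}, \S3 and \S6.

\begin{enumerate}
\item[(S1)] For a perfect complex $P$ of abelian groups,
$P\otimes\Lambda$ has a canonical simple structure, since
$K_1(\z)=\{\pm1\}$. It is preserved by isomorphisms defined over $\z$, and
by left multiplication by elements of $\pi$.

\item[(S2)] Simple structures on the graded pieces of a finite filtration
determine one on the whole complex, by the additivity of torsion. This
construction is transitive under refinements of filtrations. For a direct
sum it does not depend on the order of the summands. For a filtration of
$P\otimes\Lambda$ that is defined over $\z$ and has perfect graded pieces,
it gives the structure of (S1).
\end{enumerate}

\begin{theo}\label{tsimple}
In the setting of Theorem \ref{tmain}(II), suppose that $X_1$ is of finite
type over $B$. Then $h$ is a simple homotopy equivalence.
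\end{theo}

\begin{proof}
Write $\Delta_a=\Delta(D_a)$, and let $L$ be the common link. We treat
each connected component separately; let $\pi=\pi_1(\Delta_2)$. Let $M_2$
be the local system of free $\Lambda$-modules of rank one that is given by
the universal covering of $\Delta_2$. Put $M=\rho_2^*M_2$ and
$M_1=h^*M_2$. By Theorem \ref{tmain}(I) the $\pi$-torsors defining $M$ and
$\rho_1^*M_1$ are canonically isomorphic, and we have isomorphisms
$$R\Gamma(\Delta_1,M_1)\xrightarrow{\ \rho_1^*\ }R\Gamma(L,M)
\xleftarrow{\ \rho_2^*\ }R\Gamma(\Delta_2,M_2),\qquad
h^*=(\rho_1^*)^{-1}\rho_2^*.$$
The outer complexes are the duals of the cellular chain complexes of the
universal coverings. The cells give them simple structures, and $h$ is
simple if and only if $h^*$ respects these. We will show that both
correspond to the same simple structure on $R\Gamma(L,M)$.

For cells $\sigma$ of $\Delta_1$ and $\tau$ of $\Delta_2$, with interiors
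$\sigma^\circ$ and $\tau^\circ$, put
$$K_{\sigma\tau}=\rho_1^{-1}(\sigma)\cap\rho_2^{-1}(\tau),\qquad
L_{\sigma\tau}=\rho_1^{-1}(\sigma^\circ)\cap\rho_2^{-1}(\tau^\circ).$$
Let $g_a:Y\to X_a$ be the morphisms that define the equivalence of our
pairs. If $\sigma=\sigma_S$ and $\tau=\sigma_{S'}$, then (\ref{esimp})
shows that $K_{\sigma\tau}$ is the link of the open subscheme
$g_1^{-1}(X_{1,S})\cap g_2^{-1}(X_{2,S'})$ of $Y$. By Proposition
\ref{pfin}, $R\Gamma(K_{\sigma\tau},\z)$ is perfect. The set
$K_{\sigma\tau}$ is stratified by the $L_{\sigma'\tau'}$ with
$\sigma'\subset\sigma$ and $\tau'\subset\tau$. By induction on
$(\sigma,\tau)$, each $R\Gamma_c(L_{\sigma\tau},\z)$ is perfect as well.

Trivializing the $\pi$-torsor over $\sigma$ gives an isomorphism
$$R\Gamma_c(L_{\sigma\tau},M)\cong
R\Gamma_c(L_{\sigma\tau},\z)\otimes\Lambda,$$
and so a simple structure on the left hand side. Trivializing it over
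$\tau$ gives the same structure. Indeed, the two trivializations differ by
a locally constant function $K_{\sigma\tau}\to\pi$. This function takes
finitely many values, and (S1) applies to each of the corresponding direct
summands.

Order the couples $(\sigma,\tau)$ by inclusion in both entries, and choose
a total order that refines this partial order. The unions of the
$L_{\sigma\tau}$ over initial segments are closed in $L$. So we obtain a
filtration of $R\Gamma(L,M)$ with the graded pieces
$R\Gamma_c(L_{\sigma\tau},M)$. By (S2) it defines a simple structure.

This structure does not depend on the total order. Any two such orders are
connected by transpositions of adjacent incomparable elements. For two
such elements, each of the two pieces is closed in their union. Hence the
corresponding subquotient of $R\Gamma(L,M)$ is a direct sum, and (S2)
applies.

Now take a lexicographic order in which $\sigma$ comes first. The
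filtration then refines one with the graded pieces
$R\Gamma_c(\rho_1^{-1}\sigma^\circ,\z)\otimes\Lambda$. On each of these
pieces the refinement is defined over $\z$. Moreover, Lemma
\ref{ltop}(I.1) gives
$R\Gamma_c(\rho_1^{-1}\sigma^\circ,\z)=R\Gamma_c(\sigma^\circ,\z)$. By
(S1) and (S2), our simple structure corresponds under $\rho_1^*$ to the
cellular one. Taking an order in which $\tau$ comes first, we obtain the
same conclusion for $\rho_2^*$.
\end{proof}

\begin{rema}
The base $B$ enters only through Proposition \ref{pfin}. We do not prove
that $h$ is simple for arbitrary regular Noetherian schemes.
\end{rema}

\subsection{Skeleta and quotient singularities}\label{scor}

\begin{coro}\label{cskel}
Let $K$ be a complete discretely valued field, and let $V$ be a smooth
projective $K$-variety. Let $X$ be a regular proper flat $\oo_K$-model of
$V$ whose reduced special fibre $D$ is an snc divisor. Then the retraction
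of the Berkovich space $V^{an}$ onto the skeleton $i(\Delta(D))$ is
homotopic to the identity of $V^{an}$.

The simple homotopy type of the skeleton depends only on $V$.
\end{coro}

\begin{proof}
By properness, every point of $V^{an}$ has a centre on $D$. So rescaling
identifies $V^{an}$ with $L(X,D)$. Hrushovski and Loeser (\cite{hl},
Chapter 14) proved that the analytification of a quasi-projective variety
deformation retracts onto a finite simplicial complex. Let
$P\subset V^{an}$ be such a complex.

By Lemma \ref{ltop}(I.3) and Theorem \ref{tmain}(I), the composition
$P\to V^{an}\to\Delta(D)$ is a \v Cech equivalence of finite complexes.
Hence it is a homotopy equivalence, and so is $\rho$. Since
$\rho\circ i=\mathrm{id}$, the map $i\circ\rho$ is homotopic to the
identity.

Any two models are equivalent, via the closure of the diagonal of $V$ in
their product. So the last assertion follows from Theorem \ref{tsimple}.
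\end{proof}

\begin{coro}\label{cquot}
Let a finite group $G$ act on a regular local ring $(R,\mm)$ of positive
dimension. Suppose that $A=R^G$ is Noetherian and that $R$ is finite over
$A$. Let $X\to\spe A$ be a proper morphism that is an isomorphism over the
punctured spectrum. Suppose that $X$ is regular and that the reduced
closed fibre $D$ is an snc divisor. Then $\Delta(D)$ is contractible.
\end{coro}

\begin{proof}
Let $F=L(\spe R,\{\mm\})$. Blowing up $\mm$ gives an snc pair whose dual
complex is a point. By Theorem \ref{tmain}(I), $F$ is acyclic and
$1$-connected.

The group $G$ permutes transitively the extensions to $R$ of any
semivaluation on $A$. So $L(X,D)=L(\spe A)=F/G$. This space is acyclic by
Lemma \ref{ltop}(III). The map $F\to F/G$ is open and proper, and $G$
fixes the $\mm$-adic valuation. By Lemma \ref{ltop}(II), $F/G$ is
$1$-connected. Applying Theorem \ref{tmain}(I) to $(X,D)$, we see that the
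map from $\Delta(D)$ to a point is a \v Cech equivalence.
\end{proof}

\begin{rema}
1. In Corollary \ref{cskel} the multiplicities of the special fibre may be
divisible by the residue characteristic, and the residue field may be
imperfect. The homotopy is not explicit, and we do not claim that it fixes
the skeleton at all times.

2. In Corollary \ref{cquot} the order of $G$ need not be invertible in
$R$. The case of the trivial group says that any snc modification of a
regular scheme at a point of positive codimension has a contractible dual
complex.
\end{rema}

\end{document}
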